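\documentclass[reqno,12pt]{article}
\usepackage[width=16cm,height=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[proposition]{Setup}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Eh}{\mathcal{E}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ut}{\tilde u}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
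\DeclareMathOperator{\vol}{vol}

\title{Tunneling at arbitrary energy for Schr\"odinger operators on a vector bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the semi-classical tunneling splitting for $H_\hbar=\hbar^2L+\hbar W+V\cdot\mathrm{id}_\Eh$, where $V$ is a smooth mirror symmetric double well, in any dimension and at any regular energy below the barrier. The eigenfunctions are expanded under the barrier, to all orders, in terms of their values near the turning points. This gives asymptotic formulas for individual splittings and for their mean, with no assumption on the classical motion or on the minimal geodesics. For a unique non-degenerate minimal geodesic we also prove a trace formula. These results establish predictions of Creagh and Whelan.
\end{abstract}

\section{Introduction}

The subject of this paper is the tunneling effect, as $\hbar\to0$, for operators
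\[
H_\hbar=\hbar^2L+\hbar W+V\cdot\mathrm{id}_\Eh
\]
on a Hermitian vector bundle $\Eh$ over an $n$-dimensional Riemannian manifold. The potential $V$ has two wells which are mirror images of each other. Below the top of the barrier the eigenvalues then occur in pairs, and we ask for the size of the gap within a pair. We work near a fixed energy $E>\min V$, where the wells are domains and the classical motion in them may be of any kind.

At the bottom of non-degenerate wells the answer is known. Simon \cite{Si} found the exponent, and Helffer and Sj\"ostrand \cite{HS} obtained asymptotic expansions from WKB quasimodes. On vector bundles such quasimodes were constructed by Ludewig and Rosenberger \cite{LR} and applied to the splitting by Klein and Rosenberger \cite{KR}. This theory rests on the harmonic approximation, which identifies the eigenfunctions. For $E>\min V$ and $n>1$ there is no comparable description of them. The method of \cite{HS} still bounds the splitting by $e^{-S(E)/\hbar}$ up to subexponential factors, where $S(E)$ is the Agmon distance between the wells. Martinez \cite{Ma} studied when this exponent is attained. For shape resonances, Dalla Venezia and Martinez \cite{DM} proved the matching lower bound under a condition on the state inside the well. We know of no rigorous formula with a prefactor for general classical dynamics.

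Precise predictions do exist. Auerbach and Kivelson \cite{AK} and Wilkinson and Hannay \cite{WH} proposed to regard the eigenfunction as given in the well and to continue it under the barrier with a semi-classical Green's function. Creagh and Whelan \cite{CW1,CW2} derived, by formal calculations with complex trajectories, a matrix element for the individual splitting, a formula for the mean splitting and a trace formula for its oscillations.

We prove versions of all three (Thms.~\ref{ThmSplit}, \ref{ThmMean} and \ref{ThmTrace}), the first two for arbitrary configurations of minimal geodesics. They follow from Thm.~\ref{ThmWKB}, which takes the place of the WKB expansion of \cite{LR} at higher energy. Since $V$ is only smooth, complex trajectories are not available, and the boundary of the well is a caustic. We use the heat kernel instead, for exactly the time in which the trajectory in the inverted potential comes to rest on that boundary. The estimate which makes this work is a convexity inequality, valid on both sides of the caustic (Lemma \ref{LemReproduce}).

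Our formulas carry an additive error $O(\hbar^\infty)e^{-S/\hbar}$. For an eigenfunction which is $O(\hbar^\infty)$ near the relevant turning points, they show only that the splitting is at most of this size.

\section{Outline of the Results}\label{SecResults}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n=m+1\ge2$ and let $\Eh$ be a Hermitian vector bundle over $M$. We write $\langle\cdot,\cdot\rangle$ for the fiber metric and $(\cdot,\cdot)$ for $L^2$ products. A symmetric operator of Laplace type has the form $L=\nabla^*\nabla+K$ with a metric connection $\nabla$ and a symmetric endomorphism field $K$, see \cite[Prop.~2.5]{BGV}.

\begin{setup}\label{setup}
Let $H=\hbar^2L+\hbar W+V\cdot\mathrm{id}_\Eh$, with $L$ as above, $W$ a symmetric endomorphism field and $V\in C^\infty(M,\R)$. We assume the following.
\begin{enumerate}
\item $R$ is an isometric involution of $M$ whose fixed point set is a hypersurface $\Gamma$, the common boundary of two halves $M_-$ and $M_+=RM_-$. It is lifted to a unitary involution of $\Eh$ which preserves $\nabla$, $K$, $W$ and $V$.
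\item $E_0>\min V$ is a regular value of $V$, and $V>E_0$ on $\Gamma$.
\end{enumerate}
\end{setup}

Throughout, $I$ is a sufficiently small compact interval around $E_0$, we set $\ep=\hbar^{1/2}$, and $\delta>0$ is arbitrary. Estimates are uniform for $E\in I$ and small $\hbar$ unless $E$ is said to be fixed. The left well is $U_E=\{V\le E\}\cap M_-$. Let $d=d_E$ be the distance to $U_E$ in the Agmon metric $(V-E)_+g$, and let $S=S(E)=2\min_\Gamma d_E$. This is the distance from $U_E$ to $RU_E$.

Let $\lambda_1^\pm\le\lambda_2^\pm\le\dots$ be the eigenvalues of $H$ on even and odd sections. The \emph{splittings} are
\[
\Delta_j=\lambda_j^--\lambda_j^+ .
\]

\begin{definition}[One-Well Operator]
Choose a smooth $\beta\ge0$, supported in the interior of $M_+$, with $V+\beta>E_0$ on $M_+$. Let $\mu_1\le\mu_2\le\dots$ be the eigenvalues of $H^0=H+\beta$, with orthonormal eigenfunctions $u_j$. Fix a sufficiently small $\kappa>0$. A \emph{cluster} is a maximal set $\Lambda$ of consecutive indices such that neighboring $\mu_j$ differ by at most $e^{-\kappa/\hbar}$. We write $\Vv_\Lambda$ for the span of the $u_j$, $j\in\Lambda$. An \emph{$E$-state} is a unit vector of some $\Vv_\Lambda$ such that $E=\mu_j$ for some $j\in\Lambda$.
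\end{definition}

Since $H^0$ has $O(\hbar^{-n})$ eigenvalues in any bounded set, the eigenvalues of a cluster agree up to $O(\hbar^\infty)$.

For $s\in\partial U_E$ let $x(t,s)$ be the trajectory of $|\xi|^2-V$ which starts at rest at $s$, that is,
\begin{equation}\label{traj}
\dot x=2\xi,\qquad \nabla_t\xi=\nabla V,\qquad x(0)=s,\quad \xi(0)=0 .
\end{equation}
By Lemma \ref{LemGeom}, the minimum set of $d_{E_0}|_\Gamma$ has a neighborhood $\Oo\subset M$ with the following property. For $E\in I$, each $x\in\Oo$ is the endpoint $x(\tau,s)$ of a unique shortest path from $U_E$, and $(\tau,s)$ are local coordinates along this path. We call $s=s(x)$ the \emph{turning point} of $x$ and put $\Nn=T_s\partial U_E$ and $\Gamma_0=\Gamma\cap\Oo$.

\begin{definition}[Classical Data]
For $x=x(\tau,s)$ we define the positive symmetric endomorphism
\begin{equation}\label{defC}
C=2\int_0^\tau (\dd s)(\dd s)^*\big|_{x(t,s)}\,\dd t
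\end{equation}
of $\Nn$, and the Jacobian $J$ by $\vol_M=J\,\dd\tau\,\vol_{\partial U_E}$. The map $\Pi:\Eh_s\to\Eh_x$ is the solution operator of $\nabla_t+W=0$ along the path. The measure $\sigma$ on $\Gamma_0$ is the pullback of $\vol_{\partial U_E}$ under $s$.
\end{definition}

\begin{definition}[Moments at the Turning Point]\label{DefMoments}
We trivialize $\Eh$ near $s$ by radial parallel transport, fix a cutoff $\theta$ of small support with $\theta=1$ near $0$, and set
\[
\ut(Y)=\ep^{n/2}\theta(\ep|Y|)\,u(\exp_s\ep Y),\qquad Y\in T_sM .
\]
Write $Y=Y'+Y_n\nabla V/|\nabla V|$ with $Y'\in\Nn$, and let
\[
\varphi_C(Y)=(2\pi)^{-m/2}(\det C)^{-1/2}\exp\bigl(-\tfrac12C^{-1}Y'\cdot Y'-\tfrac12Y_n^2\bigr).
\]
The \emph{moments} of $u$ and its \emph{tunneling amplitude} are
\[
F_k(x)=\int (Y')^{\otimes k}\,\varphi_C(Y)\,\ut(Y)\,\dd Y,\qquad
Bu(x)=\hbar^{-n/4}|\nabla V(s)|^{1/2}\,\Pi F_0(x).
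\]
\end{definition}

Thus $Bu(x)$ is the pairing of $u$ with an explicit Gaussian wave packet at rest at the turning point. It involves no exponentially small quantity.

\begin{theorem}[Eigenfunctions under the Barrier]\label{ThmWKB}
In Setup \ref{setup}, for each $N$, each $E$-state $u$ and $x\in\Oo$,
\[
u(x)=\frac{e^{-d(x)/\hbar}}{\sqrt{2\pi J(x)}}\Bigl(Bu(x)+\hbar^{-n/4}\sum_{i=1}^N\ep^i\mathcal L_i(F)(x)+O(\hbar^{-n/4}\ep^{N+1})\Bigr).
\]
Each $\mathcal L_i(F)$ is a finite linear combination of the moments $F_k(x)$. Its coefficients are smooth in $(E,x)$ and independent of $u$ and $\hbar$.
\end{theorem}

For $A=R$ or $A=1$, acting on $\Eh|_\Gamma$, we put
\begin{align*}
q_A(u)&=\frac\hbar\pi\int_{\Gamma_0}e^{-2d/\hbar}\,\langle Bu,A\,Bu\rangle\,\dd\sigma,\\
Z_A(E)&=(4\pi\hbar)^{-m/2}\int_{\Gamma_0}e^{-2d/\hbar}\,\frac{\tr(\Pi^*A\Pi)}{\sqrt{\det C}}\,\dd\sigma .
\end{align*}
For scalar operators $R=1$ on $\Eh|_\Gamma$, and the two choices of $A$ coincide. Our main results are the next two theorems.

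\begin{theorem}[The Splitting]\label{ThmSplit}
In Setup \ref{setup}, let $\Lambda$ be a cluster and $E=\mu_j\in I$ with $j\in\Lambda$. There is a Hermitian form $q$ on $\Vv_\Lambda$ with the following properties.
\begin{enumerate}
\item Up to $O(\hbar^\infty e^{-S/\hbar})$, the numbers $\lambda_k^\pm$, $k\in\Lambda$, are the eigenvalues of $H^0\mp q/2$ on $\Vv_\Lambda$.
\item For all unit vectors $u\in\Vv_\Lambda$,
\[
q(u)=q_R(u)+O(\hbar^{1/2-\delta})\,q_1(u)+O(\hbar^\infty e^{-S/\hbar}).
\]
\end{enumerate}
In particular, if $\Lambda=\{j\}$ and $R=1$ on $\Eh|_\Gamma$, then
\begin{equation}\label{individual}
\Delta_j=\bigl(1+O(\hbar^{1/2-\delta})\bigr)\frac\hbar\pi\int_{\Gamma_0}e^{-2d/\hbar}|Bu_j|^2\,\dd\sigma+O(\hbar^\infty e^{-S/\hbar}).
\end{equation}
\end{theorem}

\begin{remark}\label{RemCluster}
For a general cluster, Weyl's inequalities place each $\Delta_k$ in the range of $q$ on the unit sphere, and taking traces gives $\sum_\Lambda\Delta_k=\sum_\Lambda q(u_k)$. Both statements hold up to $O(\hbar^\infty e^{-S/\hbar})$.
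\end{remark}

\begin{theorem}[The Mean Splitting]\label{ThmMean}
In Setup \ref{setup}, let $\chi\in C^1_c((-1,1))$. For $\ell\ge\hbar$ and $[E-\ell,E+\ell]\subset I$,
\[
\sum_j\chi\Bigl(\frac{\mu_j-E}\ell\Bigr)\frac{\Delta_j}{Z_1(\mu_j)}
=\frac1\pi\int\chi\Bigl(\frac{E'-E}\ell\Bigr)\frac{Z_R(E')}{Z_1(E')}\,\dd E'
+O\bigl(\hbar^{1/2-\delta}\ell+(\hbar\ell)^{1/2}\bigr).
\]
\end{theorem}

For scalar operators, the splittings therefore add up to $Z_1(E)/\pi$ per unit of energy, on every scale $\ell\gg\hbar$ and whatever the classical motion. The Agmon distance is sharp up to powers of $\hbar$:

\begin{corollary}\label{Cor}
We have $e^{-S/\hbar}\lesssim Z_1\lesssim\hbar^{-m/2}e^{-S/\hbar}$, and $|\Delta_j|\lesssim\hbar Z_1(\mu_j)$ for all $\mu_j\in I$. If $R=1$ on $\Eh|_\Gamma$, each fixed open subinterval of $I$ contains a $\mu_j$ with $\Delta_j\gtrsim\hbar^nZ_1(\mu_j)$.
\end{corollary}

On the scale $\ell=\hbar$ the classical motion becomes visible. Assume that $d_{E_0}|_\Gamma$ has a unique minimum point and that it is non-degenerate. The same then holds for $E\in I$. Fix $E$ in the interior of $I$ and let $s,\Nn,C,\Pi$ belong to the minimum point $x_E$. Let $G$ be the Hessian of $2d\circ(s|_\Gamma)^{-1}$ at $s$, and define on $L^2(\Nn,\Eh_s)$
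\[
\mathcal T=e^{\frac12C\partial\cdot\partial}\,e^{-\frac12GY'\cdot Y'}\,e^{\frac12C\partial\cdot\partial}\otimes\Pi^*R\Pi .
\]
Consider the trajectory of $|\xi|^2+V$ through $(s,0)$. If it is periodic, let $t_1$ be its minimal period and $\alpha=\oint\xi\,\dd x$ its action. Let $\mathcal M$ be the unitary operator on $L^2(\Nn,\Eh_s)$ which quantizes its linearized Poincar\'e map, as defined in \eqref{defM}. If the trajectory is not periodic, sums over $k$ reduce to the term $k=0$.

\begin{theorem}[Trace Formula]\label{ThmTrace}
Under these assumptions, let $f(e)=\frac1{2\pi}\int\hat f(t)e^{-ite}\,\dd t$ with $\hat f\in C_c^\infty(\R)$. Then
\[
\sum_{\mu_j\in I}\Delta_j\,e^{S(\mu_j)/\hbar}f\Bigl(\frac{\mu_j-E}\hbar\Bigr)
=\frac\hbar\pi\sum_{k\in\mathbb Z}\hat f(kt_1)\,e^{ik\alpha/\hbar}\,\Tr(\mathcal M^k\mathcal T)+O(\hbar^{3/2-\delta}).
\]
\end{theorem}

\begin{remark}
The linearized Poincar\'e map of the minimal geodesic, reflected at $\Gamma$, is
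$\mathsf P=\left(\begin{smallmatrix}1&C\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\G&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&C\\0&1\end{smallmatrix}\right)$.
Gaussian integration gives
\[
\Tr\mathcal T=\frac{\tr(\Pi^*R\Pi)}{\sqrt{\det(2CG)}}=\frac{\tr(\Pi^*R\Pi)}{\sqrt{|\det(1-\mathsf P)|}},\qquad
Z_R=e^{-S/\hbar}\bigl(\Tr\mathcal T+O(\hbar)\bigr).
\]
In the scalar case $Z_R/\pi$ is thus the mean splitting density of \cite[Eq.~(3)]{CW2}, and \eqref{individual} is a form of the matrix element of that paper. The terms $k\ne0$ correspond to those complex periodic orbits of \cite{CW1} whose imaginary action is minimal.
\end{remark}

\begin{remark}
The results apply to $-\hbar^2\Delta+V$ on $\R^n$ if $\liminf_{|x|\to\infty}V>E_0$. Indeed, by Agmon estimates, passing to a large torus changes the eigenvalues in question by an exponentially small amount with an exponent as large as we please.
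\end{remark}

Section \ref{SecGeom} collects the geometric facts and the decay estimate. In Section \ref{SecHeat} we express $u$ under the barrier by an integral around the turning point. Rescaling this integral in Section \ref{SecRescale} yields Thm.~\ref{ThmWKB}. Sections \ref{SecSplit} and \ref{SecSums} contain the proofs of the remaining results.

\section{Geometry and Decay}\label{SecGeom}

From now on we assume Setup \ref{setup}. All constructions are made on an interval $I'$ slightly larger than $I$ and depend smoothly on $E$. The constants $c,N>0$ may change from line to line. We identify vectors and covectors by $g$, and $\nu$ is the unit normal of $\Gamma$ pointing into $M_+$.

We call $(E,x)$ \emph{regular} if $d(x)<S$ and $x=x(\tau,s)$ with $\tau>0$, where this arc is the only shortest path from $U_E$ to $x$, avoids $\supp\beta$, and $(t,s)\mapsto x(t,s)$ is a local diffeomorphism along it for $t>0$.

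\begin{lemma}\label{LemGeom}
\begin{enumerate}
\item Near $\partial U_E$ there are smooth coordinates $(r,s)$ such that $U_E=\{r\le0\}$, $x(\tau,s)=(\tau^2,s)$ and $d=r_+^{3/2}f_0(r,s)$ with $f_0>0$ smooth.
\item The regular set is open. On it, $d$, $\tau$ and $s$ are smooth, $\xi=\nabla d$ along \eqref{traj}, and $\partial_\tau=2\nabla d$.
\item The minimum points of $d_{E_0}|_\Gamma$ are regular, and $\partial_\nu d>0$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $x(\tau,s)=\exp_s(\tau^2\nabla V+O(\tau^4))$ is even in $\tau$. Hence it is a smooth function of $(\tau^2,s)$, and it extends to coordinates $(r,s)$ on a two-sided collar. The function
\[
\phi=\int_0^\tau2|\xi|^2\,\dd t=\tfrac23|\nabla V|^2\tau^3+O(\tau^5)
\]
is odd in $\tau$, so it has the form claimed for $d$. By the method of characteristics, $\nabla\phi=\xi$ and $|\nabla\phi|^2=V-E$. A path from $U_E$ to $x$ therefore has Agmon length at least $\phi(x)$ if it stays in the collar, and at least a fixed constant otherwise. Thus $d=\phi$ near $\partial U_E$.

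For small $d_0>0$, the set $\{d=d_0\}$ is a smooth compact hypersurface. On $\{d_0\le d<S\}$ the Agmon metric is Riemannian, $d-d_0$ is the distance to this hypersurface, and the normal geodesics are the arcs \eqref{traj}. The second statement is the usual one on the complement of the cut locus. Its proof uses only the inverse function theorem and the fact that limits of shortest paths are shortest, so it allows the parameter $E$.

Finally, let $x_0$ be a minimum point. A shortest path from $U_{E_0}$ to $x_0$ lies in $M_-$. Together with its mirror image it joins the wells and has length $S$, which is minimal. So it is an unbroken geodesic, meets $\Gamma$ orthogonally and remains shortest beyond $x_0$. Hence $x_0$ precedes the cut point.
\end{proof}

We choose $\Oo$ and $I'$ such that $I'\times\overline\Oo$ is regular and $\partial_\nu d>0$ on $\overline{\Gamma_0}$, and such that $d\ge S/2+c$ on $\Gamma\setminus\Oo$ and on $\supp\beta$. Since $\partial_\tau=2\nabla d$, we have
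\begin{equation}\label{sigma}
J\,\dd\sigma=2\,\partial_\nu d\;\dd\vol_\Gamma .
\end{equation}

Next we linearize the flow along a regular arc. We use the coordinates $(\tau,s)$, with $s$ orthonormal at the turning point, and the momentum $\zeta=\xi-\nabla d$. Let $C(t)$ be the integral \eqref{defC} up to time $t$.

\begin{lemma}[The Linearized Flow]\label{LemLin}
For a solution $(\delta x,\delta\zeta)$ of the linearized flow, $\delta\zeta$ is constant, and
\begin{equation}\label{shear}
\delta x(t')=\delta x(t)+\mathbf C\,\delta\zeta,\qquad \mathbf C=2\int_t^{t'}g^{-1},\qquad 0<t<t' .
\end{equation}
The $ss$-block of $\mathbf C$ is $C(t')-C(t)$. The solution with $\delta x(0)=Y'\in\Nn$ and $\delta\xi(0)=\eta'+\eta_n\nabla V/|\nabla V|$, $\eta'\in\Nn$, satisfies
\begin{equation}\label{jacobi}
\delta s(t)=Y'+C(t)\eta',\qquad\text{and}\qquad\delta\tau(t)=\eta_n/|\nabla V(s)|\quad\text{if }\eta'=0 .
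\end{equation}
\end{lemma}

\begin{proof}
We have $|\xi|^2-V+E=\zeta(\partial_\tau)+|\zeta|^2$. Linearizing Hamilton's equations at $\zeta=0$ gives \eqref{shear}. The solutions with $\eta'=0$ arise by varying $s$ and shifting time in \eqref{traj}. They have $\delta\zeta=0$ and satisfy \eqref{jacobi}. For general $\eta'$, conservation of the symplectic product with these solutions shows that $\delta\zeta=\eta'\cdot\dd s$. Since $s$ is smooth up to $\partial U_E$, we have $\delta s(t)\to Y'$ as $t\to0$. Now \eqref{jacobi} follows from \eqref{shear}.
\end{proof}

We need the Agmon estimate with polynomial loss. The weight in its proof is taken from \cite{HS}.

\begin{lemma}\label{LemAgmon}
For each $k$ there is an $N$ such that all $E$-states satisfy, on $M$,
\[
|\nabla^ku|\lesssim\hbar^{-N}e^{-d/\hbar},\qquad |(H^0-E)u|=O(\hbar^\infty)e^{-d/\hbar}.
\]
\end{lemma}

\begin{proof}
Since a cluster has $O(\hbar^{-n})$ elements and width $O(\hbar^\infty)$, it suffices to prove the first bound for a normalized eigenfunction $u$ with eigenvalue $E+O(\hbar)$. Let $\phi=d-b\hbar\log\max(d/\hbar,b)$ with $b$ large. Integration by parts gives
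\[
\int\bigl(V+\beta-E-|\nabla\phi|^2\bigr)|e^{\phi/\hbar}u|^2\lesssim\hbar\,\|e^{\phi/\hbar}u\|^2,
\]
with a constant independent of $b$. Outside $U_E$ we have $|\nabla d|^2\le V+\beta-E$ almost everywhere, and $V+\beta-E\ge cd$ by Lemma \ref{LemGeom}. So on $\{d>b\hbar\}$ the bracket is at least $(V+\beta-E)b\hbar/d\ge cb\hbar$. On the complement, the bracket and $e^{\phi/\hbar}$ are bounded. Hence $\hbar\|e^{\phi/\hbar}u\|^2\lesssim1$, and $\|e^{d/\hbar}u\|\lesssim\hbar^{-N}$. As $d$ is Lipschitz, elliptic estimates on balls of radius $\hbar$ give the pointwise bounds.
\end{proof}

\section{Crossing the Turning Point}\label{SecHeat}

For small $t>0$ and $\dist(x,y)\le r_0$, let $\Aa_t(x,y)$ be the action $\int_0^t(\frac14|\dot x|^2+V)$ of the short trajectory of $|\xi|^2-V$ joining $x$ and $y$ in time $t$. After rescaling time to $[0,1]$, the equation of motion is $\ddot x=2t^2\nabla V$. This shows that
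\begin{equation}\label{action}
t\Aa_t(x,y)=\tfrac14\dist(x,y)^2+t^2\cdot(\text{smooth function of }t,x,y).
\end{equation}
The following lemma is Hadamard's construction (compare \cite[Ch.~2]{BGV}), with the potential included in the phase.

\begin{lemma}[Heat Parametrix]\label{LemHeat}
There is a section $a(\hbar,t,x,y)\in\mathrm{Hom}(\Eh_y,\Eh_x)$, smooth up to $\hbar=0$ and $t=0$, with $a(\hbar,0,x,x)=1$, such that $k_t(x,y)=(4\pi\hbar t)^{-n/2}e^{-\Aa_t/\hbar}a$ satisfies
\[
(\hbar\partial_t+H_y)k_t^*=O(\hbar^\infty)\,t^{-n/2}e^{-\Aa_t/\hbar}
\]
uniformly for small $t>0$. Moreover,
\begin{equation}\label{vanvleck}
(4\pi t)^{-n/2}a|_{\hbar=0}=(2\pi)^{-n/2}\,|\det\nabla_x\nabla_y\Aa_t|^{1/2}\,\Pi_{y\to x},
\end{equation}
where $\Pi_{y\to x}$ is the solution operator of $\nabla_t+W=0$ along the trajectory.
\end{lemma}

\begin{proof}
Fix $x$. Since $\partial_t\Aa+|\nabla\Aa|^2=V$, we have
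\[
(\hbar\partial_t+H)\bigl(t^{-n/2}e^{-\Aa/\hbar}a^*\bigr)=t^{-n/2}e^{-\Aa/\hbar}(\hbar\mathcal D+\hbar^2L)a^*,
\]
where $\mathcal D=\nabla_{\partial_t+2\nabla\Aa}+\operatorname{div}\nabla\Aa-\frac n{2t}+W$. Parametrize $y$ by $w=t\dot x(0)\in T_xM$. Then $(t,w)$ are smooth coordinates up to $t=0$, in which the trajectories are rays through the origin. Let $j(t,w)$ be the Jacobian of $w\mapsto y$. By Liouville's formula, $\operatorname{div}\nabla\Aa-\frac n{2t}=\frac12\frac{\dd}{\dd t}\log j$ along the trajectories. Hence the equations $\mathcal Da_0=0$ and $\mathcal Da_k=-La_{k-1}$ have the smooth solutions
\[
a_0=j^{-1/2}\Pi_{x\to y},\qquad a_k(t,w)=-t\,a_0(t,w)\int_0^1(a_0^{-1}La_{k-1})(\varrho t,\varrho w)\,\dd\varrho .
\]
We take $a^*=a_0+t\sum_{k\ge1}\hbar^ka_k/t$, the series being realized by Borel's lemma. Formula \eqref{vanvleck} holds because $w=-2t\nabla_x\Aa$ and $\Pi_{x\to y}^*=\Pi_{y\to x}$.
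\end{proof}

For regular $x=x(\tau,s)$ and $0<t\le\tau$ we set $x_t=x(\tau-t,s)$ and
\[
\Phi_t(x,y)=\Aa_t(x,y)-tE+d(y)-d(x).
\]
Let $\vartheta(y)$ be a cutoff, smooth in $(x,y)$, which is supported in the ball $B(x,r_0)$ and equal to $1$ on $B(x,r_0/2)$.

\begin{lemma}[Reproducing Formula]\label{LemReproduce}
Given a compact set of regular points, there are $t_0,r_0>0$ such that the following holds for all $x$ on the arcs leading to this set and all $0<t\le\min(\tau(x),t_0)$. We have $\Phi_t(x,x_t)=0$ and
\begin{equation}\label{convex}
\Phi_t(x,y)\ge\frac ct\dist(y,x_t)^2,\qquad y\in B(x,r_0).
\end{equation}
Furthermore, each $E$-state satisfies
\begin{equation}\label{reproduce}
u(x)=e^{tE/\hbar}\int\vartheta(y)\,k_t(x,y)\,u(y)\,\dd y+O(\hbar^\infty)e^{-d(x)/\hbar}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $r_0$ so small that the balls avoid $\supp\beta$ and lie in the union of $U_E$, the collar and the regular set. In normal coordinates at $x$, the function $d$ is then $C^1$ on the ball, with Hessian bounded from below. Indeed, in the collar the Hessian vanishes for $r<0$ and equals $\frac34r^{-1/2}f_0\,\dd r\otimes\dd r+O(r^{1/2})$ for $r>0$. By \eqref{action}, the Hessian of $\Aa_t(x,\cdot)$ is at least $c/t$. So for small $t_0$, the Hessian of $\Phi_t(x,\cdot)$ is at least $c/t$ in the sense of distributions, also across $\partial U_E$.

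The short trajectory from $x$ to $x_t$ is the arc \eqref{traj} run backwards. Therefore $\nabla_y\Aa_t=-\nabla d$ at $y=x_t$, and
\[
\Aa_t(x,x_t)-tE=\int2|\xi|^2=d(x)-d(x_t).
\]
Thus $\Phi_t$ and its gradient vanish at $x_t$, and \eqref{convex} follows by convexity.

We may assume that $x_t\in B(x,r_0/4)$. Let $\mathcal I(t)$ be the first term on the right of \eqref{reproduce}, so that $\mathcal I(0+)=u(x)$. By Lemma \ref{LemHeat} and the symmetry of $H$,
\[
\hbar\,\mathcal I'(t)=-e^{tE/\hbar}\int k_t\bigl([H,\vartheta]u+\vartheta(H-E)u\bigr)+O(\hbar^\infty)\,t^{-n/2}\int\vartheta\,e^{-(\Aa_t-tE)/\hbar}|u| .
\]
By Lemma \ref{LemAgmon}, the modulus of the right hand side is at most
\[
e^{-d(x)/\hbar}\,t^{-n/2}\int_{B(x,r_0)}e^{-\Phi_t/\hbar}\bigl(O(\hbar^\infty)+O(\hbar^{-N})1_{\supp\dd\vartheta}\bigr)\,\dd y .
\]
By \eqref{convex}, this is $O(\hbar^\infty)e^{-d(x)/\hbar}$ uniformly in $t$. Integration in $t$ proves \eqref{reproduce}.
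\end{proof}

\begin{proposition}[Integral Representation]\label{PropRep}
For $(E,x)$ near any regular point, each $E$-state satisfies
\begin{equation}\label{rep}
v(x):=e^{d(x)/\hbar}u(x)=\hbar^{-n/2}\int a(\hbar,x,y)\,e^{-\Psi(x,y)/\hbar}\,u(y)\,\dd y+O(\hbar^\infty).
\end{equation}
Here $a$ and $\Psi$ are smooth and independent of $u$, and $a$ is supported near $y=s=s(x)$. On this support,
\begin{equation}\label{phase}
\Psi(x,s)=0,\qquad\Psi(x,y)\ge c\dist(y,s)^2,\qquad\nabla_y^2\Psi(x,s)|_\Nn=C^{-1},
\end{equation}
and
\begin{equation}\label{ampl}
a(0,x,s)=(2\pi)^{-n/2}|\nabla V(s)|^{1/2}(J\det C)^{-1/2}\,\Pi .
\end{equation}
The formula \eqref{rep} may be differentiated in $x$.
\end{proposition}

\begin{proof}
\emph{Points with $\tau(x)<t_0$.} We use \eqref{reproduce} with $t=\tau(x)$, so that $x_t=s$. The phase $\Psi=\Aa_t-tE-d(x)$ is strongly convex in $y$. It vanishes to second order at $s$, because $\Phi_t$ and $d$ vanish there together with their gradients. This gives the first two properties in \eqref{phase}.

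The initial momentum of the trajectory from $y$ to $x$ is $-\nabla_y\Aa_t$. If $y$ is varied by $Y'\in\Nn$ with $x$ fixed, \eqref{jacobi} gives $\eta'=-C^{-1}Y'$. This is the third property. Also by \eqref{jacobi}, the map $(\eta_n,\eta')\mapsto(\delta\tau,\delta s)$ is block triangular with determinant $\det C/|\nabla V|$. Hence $|\det\nabla_x\nabla_y\Aa_t|=|\nabla V|/(J\det C)$, and \eqref{vanvleck} yields \eqref{ampl}.

\emph{Induction along the arc.} Let $t=t_0/2<\tau(x)$ and suppose that \eqref{rep} holds near $x_t$, with phase $\Psi_0$. We mark the data at $x_t$ by the index $0$. Formula \eqref{reproduce} expresses $v(x)$ as an integral of $v(z)$ against a kernel with phase $\Phi_t(x,z)$. By \eqref{convex} and $v=O(\hbar^{-N})$, we may restrict it to $z$ near $x_t$ and insert \eqref{rep} for $v(z)$. The total phase satisfies
\[
\Phi_t(x,z)+\Psi_0(z,y)\ge c\bigl(\dist(z,x_t)^2+\dist(y,s)^2\bigr)
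\]
and vanishes at $(z,y)=(x_t,s)$. Laplace's method in $z$ gives \eqref{rep} at $x$, with $\Psi=\min_z(\Phi_t+\Psi_0)$.

It remains to compute the leading terms. Let $Z$ be the displacement of $z$ in the coordinates $(\tau,s)$, and let $\iota Z$ be its $s$-component. The function $\Phi_t$ generates the flow in the variables $(x,\zeta)$. So \eqref{shear} shows that
\[
\nabla_z^2\Phi_t=\mathbf C^{-1},\qquad|\det\nabla_x\nabla_z\Aa_t|=(JJ_0\det\mathbf C)^{-1},\qquad\iota\mathbf C\iota^*=C-C_0 .
\]
For a displacement $Y'\in\Nn$ of $y$, twice the quadratic part of the total phase is
\[
\mathbf C^{-1}Z\cdot Z+C_0^{-1}(Y'-\iota Z)\cdot(Y'-\iota Z).
\]
Its minimum over $Z$ is $(C_0+\iota\mathbf C\iota^*)^{-1}Y'\cdot Y'=C^{-1}Y'\cdot Y'$. As a form in $Z$ it has determinant $\det C/(\det\mathbf C\det C_0)$. Since $\dd z=J_0\,\dd Z$ at $x_t$, the amplitude is multiplied by $(J_0\det C_0)^{1/2}(J\det C)^{-1/2}\Pi_{x_t\to x}$. This proves \eqref{phase} and \eqref{ampl} at $x$. Finitely many steps reach the given point.

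Finally, each derivative of the remainder in \eqref{rep} is polynomially bounded in $\hbar^{-1}$, by Lemma \ref{LemAgmon}. By interpolation it is $O(\hbar^\infty)$.
\end{proof}

\section{Rescaling}\label{SecRescale}

We now expand \eqref{rep} on the scale $\ep$. By a \emph{Gaussian integral} of an $E$-state $u$ we mean a function which, locally in $(E,x)$, is a finite sum of terms
\begin{equation}\label{gauss}
\hbar^{-n/4}\int_{T_sM}P(x,y/\ep)\,a(\ep,x,y)\,e^{-\Psi(x,y)/\hbar}\,u(\exp_sy)\,\dd y .
\end{equation}
Here $P$ is a polynomial in its second argument, $a$ is smooth with small support in $y$, and $\Psi$ satisfies \eqref{phase}. The moments $F_k$ are examples, and so is $\hbar^{n/4}v$ modulo $O(\hbar^\infty)$.

Since $\|\ut\|\lesssim1$, Gaussian integrals are bounded. They are also stable under $\ep\nabla_x$. To see this, write \eqref{gauss} as an integral over $M$ and differentiate. The derivative $\nabla_x\Psi$ vanishes at the point $s(x)$, so $\ep^{-1}\nabla_x\Psi$ is a combination of the $y_i/\ep$ with smooth coefficients.

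\begin{lemma}[Elimination of the Normal Variable]\label{LemElim}
Each term \eqref{gauss} has an asymptotic expansion in powers of $\ep$ whose coefficients are finite linear combinations of the moments, with coefficients smooth in $(E,x)$. The leading term is
\[
\int P(x,Y')\,a(0,x,0)\,e^{-\frac12C^{-1}Y'\cdot Y'-\frac12Y_n^2}\,\ut(Y)\,\dd Y .
\]
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the space of matrix valued Schwartz functions $\varphi$ such that each $\partial_{Y_n}^k\varphi(Y',0)$ is a polynomial times $e^{-\frac12C^{-1}Y'\cdot Y'}$. It is stable under differential operators with polynomial coefficients. We substitute $y=\ep Y$ and expand the integrand in $\ep$. Then \eqref{gauss} is asymptotic to $\sum_i\ep^i\int\varphi_i\ut$, where each $\varphi_i$ is a polynomial times $e^{-\frac12\nabla^2\Psi\,Y\cdot Y}$. By \eqref{phase}, $\varphi_i\in\mathcal C$.

Any $\varphi\in\mathcal C$ can be written as
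\[
\varphi=\varphi(Y',0)\,e^{-Y_n^2/2}+Y_n\psi,\qquad\psi\in\mathcal C .
\]
The first summand contributes a linear combination of moments. For the second we use the eigenvalue equation. In the rescaled coordinates,
\[
\ep^{-1}(H-E)\sim|\nabla V(s)|\,Y_n+\sum_{i\ge1}\ep^iD_i,
\]
where the $D_i$ are differential operators with polynomial coefficients. We pair $(H-E)u=O(\hbar^\infty)$ with $\psi$. The cutoff $\theta$ causes only errors $O(\hbar^\infty)$, and we obtain
\[
\int Y_n\psi\,\ut\sim-|\nabla V(s)|^{-1}\sum_{i\ge1}\ep^i\int(D_i^t\psi)\,\ut,\qquad D_i^t\psi\in\mathcal C .
\]
Each repetition of these two steps gains a factor $\ep$, and both steps are smooth in the parameters.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmWKB}]
Apply Lemma \ref{LemElim} to \eqref{rep}. By \eqref{ampl}, the leading term of $v$ is $(2\pi J)^{-1/2}Bu$. The local expansions are patched together by a partition of unity in $(E,x)$.
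\end{proof}

The amplitude $Bu$ may be very small. To obtain a relative error, we must bound the higher moments by $F_0$. Let $\|\cdot\|_\omega$ be the $L^2$ norm on $\Gamma_0$ with weight $\omega=e^{-(2d-S)/\hbar}$.

\begin{lemma}\label{LemMoments}
For each $k$ and $\delta>0$, we have $\|F_k\|_\omega\lesssim\hbar^{-\delta}\|F_0\|_\omega+O(\hbar^\infty)$.
\end{lemma}

\begin{proof}
We first show that the derivative along $\Gamma$ of a Gaussian integral $\mathcal I$ satisfies
\begin{equation}\label{interp}
\|\ep\nabla\mathcal I\|_\omega\lesssim\hbar^{-\delta}\|\mathcal I\|_\omega+O(\hbar^\infty).
\end{equation}
The function $D=2d-S$ is smooth and non-negative on $\Gamma_0$ and is bounded below by $c$ near $\partial\Gamma_0$. Hence $|\nabla D|\lesssim D^{1/2}$. The set $\{D>\hbar^{1-\delta}\}$ contributes $O(\hbar^\infty)$ to \eqref{interp}. We cover its complement by coordinate balls of radius $\ep\hbar^\delta$, centered in that complement and with bounded overlap. On each ball $D$ varies by $O(\hbar)$, so $\omega$ varies by a bounded factor. The interpolation inequality on such a ball reads
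\[
\|\ep\partial\mathcal I\|_{L^2}\lesssim\hbar^{-\delta}\|\mathcal I\|_{L^2}+\hbar^{\delta(l-1)}\|(\ep\partial)^l\mathcal I\|_{L^2}.
\]
Since $(\ep\partial)^l\mathcal I$ is bounded and $l$ is arbitrary, summation gives \eqref{interp}.

Now let $X$ be tangent to $\Gamma$. The derivative in direction $X$ of the normal coordinate $y$ of a fixed point of $M$ is $-\dd s(X)+O(|y|)$, and $\dd s(X)\in\Nn$. Therefore
\[
\ep\nabla_XF_k=F_{k+1}\bigl(C^{-1}\dd s(X),\cdot\bigr)+(\text{a term linear in }F_{k-1})+\ep\,(\text{a Gaussian integral}),
\]
with $F_{-1}=0$. As $\dd s:T\Gamma_0\to\Nn$ is invertible, this can be solved for $F_{k+1}$. Put $\mathfrak m_k=\sum_{i\le k}\|F_i\|_\omega$. By \eqref{interp} and Lemma \ref{LemElim}, for each $k$ and $N$ there is an $l$ with
\[
\mathfrak m_{k+1}\lesssim\hbar^{-\delta}\mathfrak m_k+\ep\,\mathfrak m_l+\hbar^N .
\]
Since $\delta$ and $N$ are arbitrary, induction on $k$ gives
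\[
\mathfrak m_k\lesssim\hbar^{-\delta}\mathfrak m_0+\hbar^{1/2-\delta}\mathfrak m_l+\hbar^N
\]
for some $l=l(k,N,\delta)$. We take $\delta<1/2$, apply this inequality to $\mathfrak m_l$, and repeat. Each step gains a factor $\hbar^{1/2-\delta}$, and every $\mathfrak m_l$ is bounded. This proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{ThmSplit}}\label{SecSplit}

The form $q$ is Herring's flux \cite{He},
\[
q(u,u')=-2\hbar^2\int_\Gamma\bigl(\langle\nabla_\nu u,Ru'\rangle+\langle u,R\nabla_\nu u'\rangle\bigr),\qquad q(u)=q(u,u).
\]
The first statement is the reduction to an interaction matrix of \cite{HS}. We include the argument, because the clusters need not have bounded size.

Let $E_1=\max I'$. Choose $\chi_1\in C_c^\infty(\operatorname{int}M_-)$ with $\chi_1=1$ near $U_{E_1}$. By the usual Agmon estimate, eigenfunctions of $H^0$ or $H$ with eigenvalue at most $E_1$ are exponentially small away from $U_{E_1}$ or $U_{E_1}\cup RU_{E_1}$, respectively. On their spans, the maps $u\mapsto(\chi_1u\pm R\chi_1u)/\sqrt2$ and $u\mapsto\sqrt2\chi_1u$ therefore preserve norms and energies up to $O(e^{-c/\hbar})$. The min-max principle gives
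\[
\min(\lambda_k^\pm,E_1)-\min(\mu_k,E_1)=O(e^{-c/\hbar}).
\]
Hence, for small $\kappa$, the $\lambda_k^\pm$ with $k\notin\Lambda$ have distance at least $\frac12e^{-\kappa/\hbar}$ from the $\mu_k$ with $k\in\Lambda$.

Fix the sign. Let $\mathcal P$ be the spectral projection for $\{\lambda_k^\pm\}_{k\in\Lambda}$ in the even or odd subspace, and let $\psi_k=(u_k\pm Ru_k)/\sqrt2$ for $k\in\Lambda$. We use Lemma \ref{LemAgmon}, together with $d+d\circ R\ge S$ on $M$ and $d\ge S/2+c$ on $\supp\beta$. This gives
\[
(\psi_k,\psi_l)=\delta_{kl}+O(\hbar^{-N}e^{-S/\hbar}),\qquad\|(H-\mu_k)\psi_k\|=O(\hbar^{-N}e^{-(S/2+c)/\hbar}).
\]
So for small $\kappa$, both $(1-\mathcal P)\psi_k$ and $(H-E)(1-\mathcal P)\psi_k$ are $O(e^{-(S/2+c/2)/\hbar})$. Write $\equiv$ for equality modulo $O(\hbar^\infty e^{-S/\hbar})$. Since $\mu_k-E=O(\hbar^\infty)$ and $(\beta u_k,u_l)\equiv0$, we obtain
\[
\bigl((H-E)\mathcal P\psi_k,\mathcal P\psi_l\bigr)\equiv\bigl((H-E)\psi_k,\psi_l\bigr)\equiv(\mu_k-E)\delta_{kl}\mp(\beta u_k,Ru_l).
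\]
On $M_+$ we have $(H-\mu_k)u_k=-\beta u_k$ and $(H-\mu_l)Ru_l=0$. On $\Gamma$ we have $\nabla_\nu Ru_l=-R\nabla_\nu u_l$. Green's formula on $M_+$ thus yields
\[
(\beta u_k,Ru_l)\equiv\tfrac12q(u_k,u_l).
\]
The $\mathcal P\psi_k$ form a basis of the range of $\mathcal P$, with Gram matrix $1+O(\hbar^{-N}e^{-S/\hbar})$. The matrix of $H-E$ just computed is $O(\hbar^\infty)$, so orthonormalizing the basis changes it by $O(\hbar^\infty e^{-S/\hbar})$. As $|\Lambda|=O(\hbar^{-n})$, all these errors hold in operator norm. This proves the first statement.

For the second, the part of $\Gamma$ outside $\Oo$ is negligible. With $u=e^{-d/\hbar}v$ we get
\[
q(u)\equiv4\hbar\int_{\Gamma_0}e^{-2d/\hbar}\bigl(\partial_\nu d\,\langle v,Rv\rangle-\operatorname{Re}\langle\hbar\nabla_\nu v,Rv\rangle\bigr)\,\dd\vol_\Gamma .
\]
By Prop.~\ref{PropRep} and Lemma \ref{LemElim}, both $v-(2\pi J)^{-1/2}Bu$ and $\hbar\nabla_\nu v$ are $\hbar^{-n/4}\ep$ times an asymptotic series in the moments. Since $|Bu|$ is comparable to $\hbar^{-n/4}|F_0|$, Lemma \ref{LemMoments} gives
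\[
\|v-(2\pi J)^{-1/2}Bu\|_\omega+\|\hbar\nabla_\nu v\|_\omega\lesssim\hbar^{1/2-\delta}\|Bu\|_\omega+O(\hbar^\infty).
\]
By \eqref{sigma}, replacing $v$ by $(2\pi J)^{-1/2}Bu$ and dropping $\nabla_\nu v$ turns the integral into $q_R(u)$. The Cauchy--Schwarz inequality bounds the error as claimed. \qed

\section{Proof of Theorems \ref{ThmMean} and \ref{ThmTrace}}\label{SecSums}

It remains to sum $q_R(u_j)$ over $j$. This is a question about the classically allowed region, and we treat it with wave packets, following Paul and Uribe \cite{PU}. Fix $E$ and $s\in\partial U_E$, and put $e_j=(\mu_j-E)/\hbar$. For $\varphi\in\Ss(T_sM,\Eh_s)$ define the section $g_\varphi$ by $(u,g_\varphi)=(\ut,\varphi)$. It is a wave packet at $(s,0)$.

We use the propagation theorem for wave packets \cite{CR,PU} in the following form. Let $(y(t),\xi(t))$ be the trajectory of $|\xi|^2+V$ through $(s,0)$, and let $\alpha(t)=\int_0^t\xi\,\dd y$. For bounded $t$, in local coordinates and with a cutoff near $y(t)$,
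\begin{equation}\label{packet}
e^{-it(H^0-E)/\hbar}g_\varphi=\ep^{-n/2}\,e^{i(\alpha(t)+\xi(t)\cdot(y-y(t)))/\hbar}\,\varphi_t\Bigl(\ep,\frac{y-y(t)}\ep\Bigr)+O_{L^2}(\hbar^\infty).
\end{equation}
The profile $\varphi_t(\ep,\cdot)\in\Ss$ is smooth in $(t,\ep)$ up to $\ep=0$, and each estimate involves finitely many seminorms of $\varphi$. The map $\varphi\mapsto\varphi_t(0,\cdot)$ is the metaplectic operator of the linearized flow, tensored with the solution operator of $\nabla_t+iW=0$. The references treat scalar operators. On a bundle, in a frame parallel along $y(t)$, the only change in the equations for the profile is that $W(y(t))$ is added to the scalar quadratic Hamiltonian, so the same proof applies.

If the trajectory is periodic, let $\mathcal F$ be this unitary map at time $t_1$. The linearized flow preserves the differential $|\nabla V|\,\dd y_n$ of $|\xi|^2+V$ at $(s,0)$. Hence $\mathcal F$ commutes with $Y_n$, and
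\begin{equation}\label{defM}
\mathcal M(\varphi|_\Nn)=(\mathcal F\varphi)|_\Nn
\end{equation}
defines a unitary operator $\mathcal M$ on $L^2(\Nn,\Eh_s)$. We fix $t_*>0$ smaller than all periods that occur for $E\in I'$, and let $\Omega=-\Delta_Y+|Y|^2$.

\begin{lemma}\label{LemPackets}
For $f$ as in Thm.~\ref{ThmTrace},
\begin{equation}\label{localweyl}
\sum_jf(e_j)\,|(\ut_j,\varphi)|^2=\frac\ep{|\nabla V(s)|}\sum_k\hat f(kt_1)\,e^{ik\alpha/\hbar}\bigl(\mathcal M^k(\varphi|_\Nn),\varphi|_\Nn\bigr)+O(\ep^2).
\end{equation}
If $\supp\hat f\subset(-t_*,t_*)$, this is uniform in $(E,s)$. Moreover, there is a $k_0$ such that, uniformly in $(E,s)$ and $e\in\R$,
\begin{equation}\label{window}
\sum_{|e_j-e|\le1}\|\Omega^{-k_0}\ut_j\|^2\lesssim\ep .
\end{equation}
\end{lemma}

\begin{proof}
The left hand side of \eqref{localweyl} is $\frac1{2\pi}\int\hat f(t)\,\mathfrak c(t)\,\dd t$, where $\mathfrak c(t)=(e^{-it(H^0-E)/\hbar}g_\varphi,g_\varphi)$. By \eqref{packet}, $\mathfrak c(t)=O(\hbar^\infty)$ away from the times $kt_1$. For $t=kt_1+\ep\tilde t$ with $\ep\tilde t$ small,
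\[
y(t)/\ep=O(\ep\tilde t^{\,2}),\qquad\xi(t)/\ep=-\tilde t\,\nabla V(s)+O(\ep\tilde t^{\,2}),\qquad\alpha(t)/\hbar=k\alpha/\hbar+O(\ep|\tilde t|^3).
\]
The overlap of two Schwartz functions is a Schwartz function of their relative shift in phase space. So for each $N$,
\[
\mathfrak c(t)=e^{ik\alpha/\hbar}\bigl(e^{-i\tilde t|\nabla V|Y_n}\mathcal F^k\varphi,\varphi\bigr)+O\bigl(\ep(1+|\tilde t|)^{-N}\bigr)+O(\hbar^\infty),
\]
and the first term decays rapidly in $\tilde t$. Integration in $\tilde t$ gives \eqref{localweyl}.

Now take $f\ge0$ with $f\ge1$ on $[-1,1]$ and $\supp\hat f\subset(-t_*,t_*)$. Translating $f$ does not change $|\hat f|$. Hence $\sum_{|e_j-e|\le1}|(\ut_j,\varphi)|^2\lesssim\int_{|t|<t_*}|\mathfrak c|\,\dd t$, which is at most $\ep$ times the square of a fixed seminorm of $\varphi$. For the eigenfunctions of $\Omega$, this seminorm grows polynomially with the eigenvalue. Summing over them gives \eqref{window}.
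\end{proof}

In $Bu_j$, the classical data are taken at the energy $\mu_j$. For $|e_j|\le\ep^{-1}$, replacing $\mu_j$ by $E$ changes the test function, written in the rescaled coordinates at $s_E(x)$, by $O(\ep|e_j|)+O(\hbar^\infty)$ in $\Ss$. Hence $Bu_j$ changes by at most
\begin{equation}\label{freeze}
O\bigl(\hbar^{-n/4}\ep\,|e_j|\bigr)\,\|\Omega^{-k_0}\ut_j\|+O(\hbar^\infty).
\end{equation}
For $\mu_j\in I'$ and $x\in\Gamma_0$ we define, at the energy $\mu_j$,
\[
b_j^A(x)=(4\pi\hbar)^{m/2}(\det C)^{1/2}\langle Bu_j,A\,Bu_j\rangle,\qquad|b_j^R|\le b_j^1 .
\]
Fix $f$ with $\hat f(0)=\int f=1$ and $\supp\hat f\subset(-t_*,t_*)$. We apply Lemma \ref{LemPackets} to $\varphi_C$ times the eigenvectors of $\Pi^*A\Pi$, and use $\|\varphi_C|_\Nn\|^2=(4\pi)^{-m/2}(\det C)^{-1/2}$. Together with \eqref{freeze} this gives, uniformly in $x$,
\begin{equation}\label{bj}
\sum_{|e_j|\le1}b_j^1(x)\lesssim1\quad(E\in I'),\qquad
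\sum_{\mu_j\in I'}f(e_j)\,b_j^A(x)=\tr(\Pi^*A\Pi)+O(\ep)\quad(E\in I).
\end{equation}

\begin{proof}[Proof of Corollary \ref{Cor}, assuming Theorem \ref{ThmMean}]
The bounds on $Z_1$ follow from $0\le2d(x)-S\lesssim\dist(x,x_0)^2$, where $x_0$ is a minimum point. By \eqref{window}, an $E$-state satisfies $|Bu|^2\lesssim\hbar^{-m/2}$, so $q_1(u)\lesssim\hbar Z_1$. The upper bound for $\Delta_j$ now follows from Remark \ref{RemCluster}. The lower bound follows from Thm.~\ref{ThmMean} with fixed $\ell$, because the sum there has $O(\hbar^{-n})$ terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMean}]
Write $\chi_\ell(E')=\chi((E'-E)/\ell)$. Let $p(x,E')$ be the probability density on $\Gamma_0$, with respect to $\vol_\Gamma$, obtained by normalizing the integrand of $Z_1(E')$. It is proportional to $e^{-2d/\hbar}$ times a smooth positive function. Put $T=-2\partial_{E'}d$, and let $\overline T$ and $\operatorname{Var}$ be its mean and variance under $p$. Differentiation gives
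\begin{equation}\label{var}
\hbar\,\partial_{E'}p=\bigl(T-\overline T+O(\hbar)\bigr)p,\qquad\hbar\,\partial_{E'}\overline T=\operatorname{Var}+O(\hbar),
\end{equation}
and also $\hbar\,\partial_{E'}\log Z_1=O(1)$. In particular, $\chi_\ell/Z_1$ is constant on a cluster up to $O(\hbar^\infty e^{S/\hbar})$. By Remark \ref{RemCluster} we may therefore replace $\Delta_j$ by $q(u_j)$, with a total error $O(\hbar^\infty)$.

Put $w=\chi_\ell\,p/\tr(\Pi^*\Pi)$. Then
\[
\chi_\ell(\mu_j)\frac{q_A(u_j)}{Z_1(\mu_j)}=\frac\hbar\pi\int_{\Gamma_0}w(x,\mu_j)\,b_j^A(x)\,\dd\vol_\Gamma .
\]
On an energy interval of length $\hbar$, the density $p$ varies by a bounded factor. So by \eqref{bj}, the terms $q_1(u_j)/Z_1(\mu_j)$ from such an interval add up to $O(\hbar)$. By Thm.~\ref{ThmSplit}, replacing $q$ by $q_R$ thus costs $O(\hbar^{1/2-\delta}\ell)$.

For fixed $x$ we write
\[
\hbar\sum_jw(\mu_j)b_j^R=\int\sum_jw(\mu_j)\,f\Bigl(\frac{\mu_j-E'}\hbar\Bigr)b_j^R\,\dd E'
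\]
and replace $w(\mu_j)$ by $w(E')$. Since $f$ decays rapidly, the first part of \eqref{bj} bounds the error by a constant times $\hbar\int|\partial_{E'}w|\,\dd E'$. By the second part, the remaining integral is $\int w\,(\tr(\Pi^*R\Pi)+O(\ep))\,\dd E'$. Integration over $\Gamma_0$ and division by $\pi$ give the main term of the theorem, up to $O(\ep\ell)$.

Finally, $\overline T$ is bounded, so \eqref{var} implies $\int_I\operatorname{Var}\,\dd E'=O(\hbar)$. By the Cauchy--Schwarz inequality,
\[
\hbar\iint|\partial_{E'}w|\,\dd E'\,\dd\vol_\Gamma\lesssim\hbar+\int_{E-\ell}^{E+\ell}\operatorname{Var}^{1/2}\dd E'\lesssim(\hbar\ell)^{1/2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTrace}]
The function $S$ is now smooth. As before, we may replace $\Delta_j$ by $q(u_j)$. Indices with $|e_j|>\hbar^{-\delta}$ contribute $O(\hbar^\infty)$.

Let $\ut_j$ be the rescaling at the turning point $s$ of $x_E$. We parametrize $x\in\Gamma_0$ near $x_E$ by $Z\in\Nn$, where $\ep Z$ is the normal coordinate of $s_E(x)$ in $\partial U_E$. By non-degeneracy, only $|Z|\le\hbar^{-\delta}$ matters in $q_A(u_j)$. In this range, by Taylor's formula and as in \eqref{freeze}, the data at the energy $\mu_j$ satisfy
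\begin{align*}
e^{-(2d-S)/\hbar}\,\dd\sigma&=\ep^m\,e^{-\frac12GZ\cdot Z}\bigl(1+O(\hbar^{1/2-N\delta})\bigr)\,\dd Z,\\
Bu_j(x)&=\hbar^{-n/4}|\nabla V(s)|^{1/2}\,\Pi\Bigl(\int\varphi_C(Y-Z)\,\ut_j(Y)\,\dd Y+O(\hbar^{1/2-N\delta})\|\Omega^{-k_0}\ut_j\|+O(\hbar^\infty)\Bigr).
\end{align*}
Here $N$ is independent of $\delta$, and nearby fibers are identified by parallel transport, which commutes with $R$ along $\Gamma$.

Let $\mathsf e_a$ be an orthonormal eigenbasis of $\Pi^*R\Pi$ with eigenvalues $\rho_a$, and let $\varphi_{Z,a}=\varphi_C(\cdot-Z)\mathsf e_a$. By \eqref{window}, the errors above and the error of Thm.~\ref{ThmSplit} contribute $O(\hbar^{3/2-N\delta})$ to the sum. Since $\hbar^{-n/2}\ep^m=\ep^{-1}$, what remains is
\[
\frac\hbar\pi\,\frac{|\nabla V(s)|}\ep\int_\Nn e^{-\frac12GZ\cdot Z}\sum_a\rho_a\sum_jf(e_j)\,|(\ut_j,\varphi_{Z,a})|^2\,\dd Z .
\]
We apply \eqref{localweyl}, whose error grows at most polynomially in $Z$. The function $\varphi_C(\cdot-Z)|_\Nn$ is the integral kernel of $e^{\frac12C\partial\cdot\partial}$, so
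\[
\int_\Nn e^{-\frac12GZ\cdot Z}\sum_a\rho_a\bigl(\mathcal M^k(\varphi_{Z,a}|_\Nn),\varphi_{Z,a}|_\Nn\bigr)\,\dd Z=\Tr(\mathcal M^k\mathcal T).
\]
As $\delta$ is arbitrary, the theorem follows.
\end{proof}

\begin{thebibliography}{CW2}

\bibitem[AK]{AK} A.~Auerbach, S.~Kivelson, \emph{The path decomposition expansion and multidimensional tunneling}, Nucl. Phys. B 257 (1985), 799--858.

\bibitem[BGV]{BGV} N.~Berline, E.~Getzler, M.~Vergne, \emph{Heat Kernels and Dirac Operators}, Springer, 1992.

\bibitem[CR]{CR} M.~Combescure, D.~Robert, \emph{Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow}, Asymptot. Anal. 14 (1997), 377--404.

\bibitem[CW1]{CW1} S.~C.~Creagh, N.~D.~Whelan, \emph{Complex periodic orbits and tunneling in chaotic potentials}, Phys. Rev. Lett. 77 (1996), 4975--4979; arXiv:chao-dyn/9608002.

\bibitem[CW2]{CW2} S.~C.~Creagh, N.~D.~Whelan, \emph{A matrix element for chaotic tunnelling rates and scarring intensities}, Ann. Phys. 272 (1999), 196--242; arXiv:chao-dyn/9808014.

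\bibitem[DM]{DM} M.~Dalla Venezia, A.~Martinez, \emph{Widths of highly excited shape resonances}, arXiv:1603.06791.

\bibitem[He]{He} C.~Herring, \emph{Critique of the Heitler--London method of calculating spin couplings at large distances}, Rev. Mod. Phys. 34 (1962), 631--645.

\bibitem[HS]{HS} B.~Helffer, J.~Sj\"ostrand, \emph{Multiple wells in the semi-classical limit I}, Comm. Partial Differential Equations 9 (1984), 337--408.

\bibitem[KR]{KR} M.~Klein, E.~Rosenberger, \emph{The tunneling effect for Schr\"odinger operators on a vector bundle}, arXiv:2005.13852.

\bibitem[LR]{LR} M.~Ludewig, E.~Rosenberger, \emph{Asymptotic eigenfunctions for Schr\"odinger operators on a vector bundle}, arXiv preprint, 2013.

\bibitem[Ma]{Ma} A.~Martinez, \emph{Estimations de l'effet tunnel pour le double puits II: \'etats hautement excit\'es}, Bull. Soc. Math. France 116 (1988), 199--229.

\bibitem[PU]{PU} T.~Paul, A.~Uribe, \emph{The semi-classical trace formula and propagation of wave packets}, J. Funct. Anal. 132 (1995), 192--249.

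\bibitem[Si]{Si} B.~Simon, \emph{Semiclassical analysis of low lying eigenvalues II. Tunneling}, Ann. of Math. 120 (1984), 89--118.

\bibitem[WH]{WH} M.~Wilkinson, J.~H.~Hannay, \emph{Multidimensional tunnelling between excited states}, Physica D 27 (1987), 201--212.

\end{thebibliography}

\end{document}
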